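\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}

\newcommand{\M}{\mathcal M}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\bn}{\mathbf n}
\newcommand{\bd}{\mathbf d}

\title[Non-collision singularities in closed curved spaces]{Non-collision singularities of three bodies in closed curved spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the $n$-body problem on a closed Riemannian manifold, with any potential that is Newtonian at short range. We show that three bodies can reach infinite speed in finite time without colliding. This happens for all masses and all energies on every closed surface of negative Euler characteristic, whatever its metric. It also happens for an open and dense set of metrics on every other closed surface, and on every closed three-dimensional manifold of negative curvature. Thus the theorems of Painlev\'e and von Zeipel fail in these spaces. We first prove a general criterion involving three geodesics, and then verify it in each case. The motions resemble those of the curved Sitnikov problem: one body circulates and repeatedly passes a binary.
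\end{abstract}

\maketitle

\section{Introduction}

\subsection{A binary and a circulating body}
We study the following motion of three gravitating bodies on a Riemannian manifold. Two of them form a tight binary, whose center travels along a geodesic loop. The third is much faster. It winds many times around a closed geodesic, and passes close to the binary each time the binary completes its loop.

The curved Sitnikov problem of Franco-P\'erez, Gidea, Levi and P\'erez-Chavela \cite{FGLP} has a similar geometry. There a massless particle is confined to a circle and keeps returning to a binary. Here all the bodies have mass and move freely, so the binary can give up energy. We show that it can do so at every passage, and that infinitely many passages can take place in finite time.

Our main result is Theorem~\ref{thm:main}. For every $n\ge3$, all positive masses and every energy, the $n$-body problem has non-collision singularities on
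\begin{itemize}
\item every closed surface of negative Euler characteristic, with any metric;
\item every other closed surface, for a $C^2$-open and dense set of metrics;
\item every closed three-dimensional manifold of negative curvature.
\end{itemize}
In particular, they exist on all closed spaces of constant negative curvature of dimension two or three. The bound $n\geq3$ is sharp (Proposition~\ref{prop:two}).

These statements follow from a general result, Theorem~\ref{thm:general}, whose hypothesis concerns geodesics only. The fast body acts on the binary as a mirror, and we need a geodesic loop that obeys the law of reflection at this mirror. Each passage is a distant flyby, so no mass has to be small and no triple collision has to be analyzed. In exchange, the energy released in a flyby is exponentially small. We prove that it does not vanish by continuing the flyby to complex initial data.

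\subsection{Singularities of the classical $n$-body problem}
In Euclidean space, Painlev\'e \cite{Pa} proved that every singularity of the three-body problem is a collision, and conjectured that this is false for more bodies. Von Zeipel \cite{vZ} showed that a non-collision singularity forces the motion to become unbounded.

Mather and McGehee \cite{MM} found unbounded motion in finite time for four bodies on a line, with regularized binary collisions. True non-collision singularities were constructed by Xia \cite{Xia} for five bodies, by Gerver \cite{Ge} for many bodies in the plane, and by Xue \cite{Xue} and Gerver, Huang and Xue \cite{GHX} for four. All these constructions restrict the masses. We take from them the idea of a shrinking binary as the source of energy, with its phase tuned at every encounter.

We also use ideas from two other subjects. Shadowing of chains of collision orbits was developed by Bolotin and MacKay \cite{BM}. The energy exchange in a distant flyby was computed formally by Heggie \cite{He} and by Roy and Haddow \cite{RH}. Detecting such exponentially small effects near a complex singularity is the standard method in the splitting of separatrices; see \cite{GMS} for the restricted three-body problem.

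\subsection{The $n$-body problem in curved spaces}
The model in \cite{FGLP} was motivated by the $n$-body problem in spaces of constant curvature. Diacu, P\'erez-Chavela and Santoprete \cite{DPS} studied the singularities of that problem, and left open whether non-collision singularities exist when the curvature is not zero. Diacu \cite{Di} repeated the question and suggested that compactness might exclude them on the sphere.

Our result shows that compactness does not exclude them, and that in a compact space three bodies can be enough. It applies to positively curved spheres arbitrarily close to the round one. It does not apply to the round sphere itself, to flat tori, or to simply connected hyperbolic space, because we need a hyperbolic closed geodesic.

Section~\ref{sec:model} describes the model and its flat limit. Section~\ref{sec:general} contains the general result, and Section~\ref{sec:closed} applies it to closed manifolds. The Appendix states the facts from hyperbolic dynamics that we use.

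\section{The $n$-body problem on a Riemannian manifold}\label{sec:model}

\subsection{Description of the model}
Let $\M$ be a smooth Riemannian manifold of dimension $d\in\{2,3\}$, and consider the Hamiltonian
\[
H=\sum_{i=1}^n\frac{|p_i|^2}{2m_i}-\sum_{i<j}m_im_j\,\mathcal V(q_i,q_j).
\]
We call $\mathcal V$ \emph{Newtonian} if it is symmetric, smooth off the diagonal, and the gradient of $\mathcal V-1/\dist$ is locally bounded near the diagonal. One example is $4\pi$ times the Green function of a closed three-dimensional manifold. Another is $1/|q-q'|$ on a surface embedded in $\mathbb R^3$, which is the force law of \cite{FGLP}.

A solution on $[0,t^*)$, $t^*<\infty$, has a \emph{non-collision singularity} if it cannot be continued and the configuration has no limit as $t\to t^*$.

Put $m=m_1+m_2$, $M=m+m_3$ and $\mu_i=m_i/m$ for $i=1,2$. When $q_1$ and $q_2$ are close we describe them by a center $X\in\M$ and a vector $\rho\in T_X\M$. When $q_3$ is also close we describe it by $R\in T_X\M$:
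\begin{equation}\label{eq:coord}
q_1=\exp_X(-\mu_2\rho),\qquad q_2=\exp_X(\mu_1\rho),\qquad q_3=\exp_X(R).
\end{equation}
In the flat three-body problem, with $\Psi(Y)=Y/|Y|^3$, the equations are
\begin{equation}\label{eq:flat}
\begin{split}
\ddot\rho&=-m\Psi(\rho)+m_3\big[\Psi(R-\mu_1\rho)-\Psi(R+\mu_2\rho)\big],\\
\ddot R&=-M\big[\mu_1\Psi(R+\mu_2\rho)+\mu_2\Psi(R-\mu_1\rho)\big],\qquad \ddot X=-\tfrac{m_3}{M}\ddot R .
\end{split}
\end{equation}
We write $V=\dot R$, $U_b=\dot X$ and $U_3=\dot q_3$.

Near a circular orbit we replace $(\rho,\dot\rho)$ by Kepler elements $(L,c,\ell)$. The Kepler energy is $-k/(2L^2)$, where $k=m_1^3m_2^3/m$. The angle $\ell$ is the mean longitude, with Kepler frequency $k/L^3$. The variable $c$ consists of the eccentricity vector and, if $d=3$, the unit normal to the orbit. It has dimension $2d-2$, and rotations act on it. These elements are analytic coordinates.

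The system \eqref{eq:flat} is invariant when lengths are multiplied by $h^2$ and times by $h^3$. Velocities are then divided by $h$, and $L$ is multiplied by $h$.

\subsection{The limit of a tight binary}
For small $h$ we measure lengths in units $h^2$ and times in units $h^3$, and call the resulting variables \emph{scaled}. Vectors at $X(t)$ are written in a parallel orthonormal frame. Put $r=h^{-2}\dist(X,q_3)$.

\begin{Lemma}\label{lem:eq}
Let the bodies lie in a fixed compact set, with $q_4,\dots,q_n$ at a distance bounded below from the first three. Suppose that, in scaled variables, $|\rho|\asymp1$, the first three bodies have bounded velocities, and $r$ is larger than a suitable constant.
\begin{itemize}
\item[(a)] We have $\ddot\rho=-m\Psi(\rho)+O(r^{-3}+h^4)$, and the covariant accelerations of $X$ and $q_3$ are $O(r^{-2}+h^4)$.
\item[(b)] If $h^2r$ is small, then \eqref{eq:flat} holds with errors $O(h^4)$ in the equations for $\rho$ and $X$, and $O(h^4r)$ in the equation for $R$.
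\end{itemize}
\end{Lemma}

\begin{proof}
Fix a time, and use scaled normal coordinates centered at the position of $X$ at that time. At a point $y$ the metric is Euclidean up to $O(h^4|y|^2)$, and the Christoffel symbols are $O(h^4|y|)$. The force derived from $1/\dist(y,y')$ is the Euclidean one up to a relative error $O(h^4(|y|^2+|y'|^2))$. All other forces are bounded before scaling, hence $O(h^4)$ after it. So if $h^2r$ is small, $q_1$ and $q_2$ obey the flat equations up to $O(h^4)$, and $q_3$ does so up to $O(h^4r)$.

The smooth function $\exp_X(Y)-X-Y$ is $O(h^4|Y|^2(|X|+|Y|))$, with the corresponding bounds on derivatives. Differentiate \eqref{eq:coord} twice at the chosen time, when $X=0$. The accelerations are then related as in the flat case, up to $O(h^4)$ for $q_1,q_2$ and up to $O(h^4r)$ for $q_3$. Passing to covariant derivatives produces errors of the same sizes. This proves (b), and also (a) when $h^2r$ is small. Otherwise the attraction of $q_3$ is one of the bounded forces, and (a) follows in the same way.
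\end{proof}

\begin{Proposition}\label{prop:two}
On a closed manifold, every singularity of the two-body problem is a collision.
\end{Proposition}

\begin{proof}
If $|\rho|$ did not tend to zero at the singular time, conservation of energy would give times arbitrarily close to $t^*$ at which the state lies in a fixed compact set. The solution could then be continued. So $|\rho|\to0$, and the speeds are $O(|\rho|^{-1/2})$. The proof of Lemma~\ref{lem:eq}, with $h^2=|\rho|$ and no third body, shows that the unscaled acceleration of $X$ is bounded. Hence $X$ has a limit.
\end{proof}

\subsection{Distant flybys in the flat problem}
Let $e_1,\dots,e_d$ be an orthonormal basis and $\bn=e_1+ie_2$. We extend the scalar product bilinearly to $\mathbb C^d$ and put
\[
Z=\langle R,\bn\rangle,\qquad \tilde Z=\langle R,\bar\bn\rangle,\qquad\text{so that}\qquad |R|^2=Z\tilde Z+R_3^2 .
\]
Third components are to be omitted when $d=2$.

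Consider the solution of the equations for $\rho$ and $R$ with elements $(L_0,c,\ell_0)$ and
\begin{equation}\label{eq:data}
Z=-i\alpha,\qquad \tilde Z=i\beta,\qquad R_3=0,\qquad V=v_0e_1
\end{equation}
at the initial time. We allow complex data, and use $u=\ell-\ell_0\in\mathbb R$ as the independent variable. The solution is real when $L_0,c,\ell_0,v_0$ are real and $\beta=\bar\alpha$. It is then a flyby with impact parameter about $\operatorname{Re}\alpha$.

\begin{Lemma}\label{lem:flyby}
Fix $v>0$ and a circular orbit $\bar c$. Let $(L_0,c,v_0)$ lie in a small complex neighborhood of $(1,\bar c,v)$, and let $|\operatorname{Im}\ell_0|$ be small. There is $\alpha_0$ such that, if
\[
|\arg\alpha|<\pi/4,\qquad|\arg\beta|<\pi/4,\qquad \alpha_0<|\alpha|<2|\beta|,
\]
then the solution exists for all real $u$, and $(L,c,V)$ has limits $(L^\pm,c^\pm,V^\pm)$ as $u\to\pm\infty$. These limits are holomorphic in the data. With $\Delta V=V^+-V^-$, they have the following properties.
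\begin{itemize}
\item[(i)] $L^\pm-L_0$ and $c^\pm-c$ are $O(|\alpha|^{-3/2}|\beta|^{-1/2})$, and $V^\pm-v_0e_1=O(|\alpha\beta|^{-1/2})$.
\item[(ii)] $\langle\Delta V,e_3\rangle=O(|\alpha\beta|^{-3/2})$, and
\[
\langle\Delta V,\bn\rangle=\frac{4iM}{v_0(\alpha+\beta)}+O(|\alpha|^{-1/2}|\beta|^{-3/2}).
\]
If also $|\beta|<2|\alpha|$, then $\langle\Delta V,e_2\rangle=4M/(v_0(\alpha+\beta))+O(|\alpha|^{-2})$.
\item[(iii)] Assume that $m_3\le\min(m_1,m_2)$ and $m_3v^2=k$. Assume that $\bar c$ turns counterclockwise if $d=2$, and that its normal has a nonnegative third component if $d=3$. Fix $\alpha=2\alpha_0$ and a real $\ell_0$. As $\beta\to\infty$ and $(L_0,c,v_0)\to(1,\bar c,v)$,
\[
\beta^{1/2}(L^+-L^-)\to F(\ell_0),
\]
and the function $F$ is not constant.
\end{itemize}
\end{Lemma}

\begin{proof}
Put $a=v_0L_0^3/k$. We cut $Z^{1/2}$ along the positive imaginary axis and $\tilde Z^{1/2}$ along the negative one.

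Suppose that $L$, $c$ and $V$ stay close to their initial values on an interval around $u=0$. Then $Z-(au-i\alpha)$, $\tilde Z-(au+i\beta)$ and $R_3$ are at most small multiples of $|u|$. So the cuts are avoided, and
\[
|Z|\asymp|\alpha|+|u|,\qquad|\tilde Z|\asymp|\beta|+|u|,\qquad |Z|\lesssim|\tilde Z| .
\]
For a fixed vector $b$, the function $\theta\mapsto\langle\Psi(R+\theta\rho),b\rangle$ is holomorphic in a disc of radius comparable to $|Z|$. There it is $O((|\langle R,b\rangle|+|Z|)|Z\tilde Z|^{-3/2})$. The terms linear in $\rho$ cancel in $\ddot R$, so Cauchy's estimates give
\begin{align}
&|dL/du|+|dc/du|+|\dot\ell-k/L^3|\lesssim|Z|^{-5/2}|\tilde Z|^{-1/2},\label{eq:rate1}\\
&\langle\ddot R,b\rangle=-M\langle R,b\rangle|R|^{-3}+O\big((|\langle R,b\rangle|+|Z|)\,|Z|^{-7/2}|\tilde Z|^{-3/2}\big).\label{eq:rate2}
\end{align}
Integrating over $u$, with $b=\bn$ and $b=\bar\bn$, bounds the changes of $L$, $c$, $V_1$ and $V_2$ as in (i). If $S=\sup|V_3|$, then $|R_3|\lesssim S|u|$. So \eqref{eq:rate2} with $b=e_3$ gives $S\lesssim S/|\beta|+|\alpha\beta|^{-3/2}$, and hence $S\lesssim|\alpha\beta|^{-3/2}$.

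For large $\alpha_0$ these bounds improve on our supposition, which therefore holds for all $u$. The limits exist locally uniformly in the data, so they are holomorphic. This proves (i) and the first claim of (ii).

By (i), we may replace $Z$, $\tilde Z$ and $\dot\ell$ in \eqref{eq:rate2} by $au-i\alpha$, $au+i\beta$ and $k/L_0^3$, with relative errors $O(|\alpha\beta|^{-1/2})$. Now
\[
\int_{\mathbb R}(au-i\alpha)^{-1/2}(au+i\beta)^{-3/2}\,du=\frac{-4i}{a(\alpha+\beta)},
\]
as one sees by differentiating $(au-i\alpha)^{1/2}(au+i\beta)^{-1/2}$. This gives the formula for $\langle\Delta V,\bn\rangle$. When $|\alpha|\asymp|\beta|$ the same formula, with the opposite sign, holds for $\bar\bn$. This proves (ii).

For (iii), we have $\dot L=\partial_\ell W$, where
\[
W=m_3\big(m_1|R+\mu_2\rho|^{-1}+m_2|R-\mu_1\rho|^{-1}\big).
\]
For fixed $u$ we have $|R+\theta\rho|^2/(i\beta)\to au-i\alpha+\theta\zeta$, where $\zeta=\langle\rho,\bn\rangle$ and now $a=v/k$. By \eqref{eq:rate1} and dominated convergence, the limit $F(\ell_0)$ exists. It is a nonzero multiple of
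\[
\int_{\mathbb R}\partial_\ell\Big[m_1(au-i\alpha+\mu_2\zeta)^{-1/2}+m_2(au-i\alpha-\mu_1\zeta)^{-1/2}\Big]_{\ell=\ell_0+u}du .
\]
On the circular orbit $\zeta=Ae^{i\ell}+Be^{-i\ell}$, where $|A|+|B|=|\rho|$. Our assumption on its orientation gives $|A|\geq|B|$, so $A\ne0$.

Expand the integrand in powers of $\zeta$. Euler's integral for the Gamma function gives, for $p\geq1$,
\[
\binom{-1/2}{p}\int_{\mathbb R}e^{2iu}(au-i\alpha)^{-p-1/2}\,du=C\,\frac{(-2i/a)^p}{p!},
\]
where $C\neq0$ does not depend on $p$. Hence the coefficient of $e^{2i\ell_0}$ in $F$ is a nonzero multiple of
\[
m_1\mu_2^2\,f\Big(\frac{4\mu_2^2AB}{a^2}\Big)+m_2\mu_1^2\,f\Big(\frac{4\mu_1^2AB}{a^2}\Big),\qquad f(y)=\sum_{j\ge0}\frac{(-y)^j}{j!\,(j+2)!}.
\]
Let $v_1,v_2$ be the speeds of $q_1,q_2$ about their center. The two arguments of $f$ have moduli at most $v_1^2/v^2$ and $v_2^2/v^2$. These are at most $1$, because $m_1v_1^2+m_2v_2^2=k=m_3v^2$ and $m_3$ is the smallest mass. For $|y|\le1$ we have $|f(y)-\frac12|<\frac14$. So the coefficient is not zero.
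\end{proof}

\section{A general result on non-collision singularities}\label{sec:general}

A \emph{mirror configuration} in $\M$ is a triple of geodesics $(\gamma,\Gamma,\sigma)$ with the following properties.
\begin{itemize}
\item[(M1)] $\gamma$ is a hyperbolic closed geodesic, and $\Gamma$ is a unit speed geodesic transversally homoclinic to it. At $\Gamma'(0)$, the stable and unstable manifolds of $\gamma$ in the unit tangent bundle are transverse to the fiber over $X_0=\Gamma(0)$.
\item[(M2)] $\sigma:[0,1]\to\M$ is an orientation preserving geodesic loop at $X_0$. Its endpoints are not conjugate, and its initial and final velocities differ. If $\sigma_s$ is the nearby loop at $\Gamma(s)$, then $s=0$ is a nondegenerate critical point of the length of $\sigma_s$.
\item[(M3)] Wherever $\sigma$ meets $\gamma$, the vector $J=\partial_s\sigma_s|_{s=0}$ is not a multiple of the tangent to $\gamma$.
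\end{itemize}
By the first variation formula, (M2) says that the jump of the velocity of $\sigma$ at $X_0$ is orthogonal to $\Gamma$. This is the law of reflection. Condition (M3) only serves to exclude unwanted encounters.

\begin{Theorem}\label{thm:general}
Assume that $\M$ contains a mirror configuration. For every Newtonian potential, every $n\ge3$, all positive masses and every value of the energy, there is a continuum of solutions with a non-collision singularity. They stay in a compact subset of $\M$. Three of the bodies have no limit position, and the others have one. With a suitable numbering of the bodies,
\[
\dist(q_1,q_2)\asymp(t^*-t)^2,\qquad|\dot q_3|\asymp(t^*-t)^{-1}.
\]
\end{Theorem}

The proof uses Lemmas~\ref{lem:chain}--\ref{lem:half} below. They construct an idealized motion that repeats itself with $L$ multiplied by a factor $\lambda\neq1$, and compare it with the true motion.

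Choose any three bodies and number them so that $m_3$ is the smallest of the three masses. Place the other bodies, at rest, at distinct points outside the compact set $\gamma\cup\Gamma\cup\sigma$.

For $X$ near $X_0$, let $l(X)$ be the length of the loop at $X$ close to $\sigma$. Let $u^+(X)$ and $u^-(X)$ be its initial and final unit velocities, so that $\nabla l=u^--u^+$. Let $P(X)$ be the parallel transport along it. We use a smooth orthonormal frame near $X_0$ in which, at $X_0$, we have $e_1=\Gamma'(0)$ and $e_2$ is a positive multiple of $u^--u^+$.

The rotation $\bar P=P(X_0)$ maps $u^+$ to $u^-$, so it is not the identity. Choose a circular orbit $\bar c$ fixed by $\bar P$ and oriented as in Lemma~\ref{lem:flyby}(iii). If $d=3$, its normal lies along the axis of $\bar P$. Then $\bar c$ is a nondegenerate fixed point of the map $c\mapsto\bar Pc$.

The third body will use much longer loops. Let $\Pi$ be a Poincar\'e map of $\gamma$. The diagonal is transverse to the stable manifold of the fixed point of $\Pi^{-1}\times\Pi$. By the inclination lemma, the graph of $\Pi^{2N}$ contains a disc that converges in $C^1$, as $N\to\infty$, to the product of the local stable and unstable manifolds of $\Pi$.

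Transport this disc by the flow and use (M1). For large $N$, any two points in a fixed neighborhood of $X_0$ are then joined by a geodesic that follows $\Gamma$ to $\gamma$, makes about $2N$ turns, and follows $\Gamma$ back. Its endpoints are not conjugate. When both points equal $X$, denote its length by $l_N(X)$ and its initial and final unit velocities by $u_N^+(X)$ and $u_N^-(X)$.

The fields $u_N^\pm$ converge in $C^1$ to fields $u^\pm_\infty$, whose graphs are pieces of the stable and unstable manifolds of $\gamma$. Also $l_N/N\to2l_\gamma$ in $C^1$, where $l_\gamma$ is the length of $\gamma$.

Suppose that the binary and the third body leave $X$ along these two loops and return after the same time $T$. If each encounter is a copy of the previous one with velocities divided by $\lambda$, then the outgoing and incoming velocities at $X$ are
\begin{equation}\label{eq:U}
U_b^+=\frac{l\,u^+}{T},\quad U_3^+=\frac{l_Nu_N^+}{T},\quad U_b^-=\frac{\lambda\,l\,u^-}{T},\quad U_3^-=\frac{\lambda\,l_Nu_N^-}{T}.
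\end{equation}
Conservation of momentum in the encounter requires
\begin{equation}\label{eq:balance}
m\,l\,(u^+-\lambda u^-)+m_3\,l_N\,(u_N^+-\lambda u_N^-)=0 .
\end{equation}
We fix $T$ by $\lambda^2(ml^2+m_3l_N^2)=kT^2$. The total energy is then zero if the binary comes in with $L=1$ and goes out with $L=\lambda$. Put
\[
\lambda=1+\eta/N,\qquad V_*=U_3^--U_b^-,\qquad D_*=N(U_3^+-U_b^+-V_*),\qquad \bd=(V_*,D_*,P).
\]

\begin{Lemma}\label{lem:chain}
For large $N$ and $|\eta|\le N^{-1/2}$, equation \eqref{eq:balance} has a solution $X_N(\eta)$, smooth in $\eta$, at which its derivative in $X$ is invertible. As $N\to\infty$, uniformly in $\eta$,
\[
X_N\to X_0,\qquad X_N'\to s_1\Gamma'(0),\qquad \bd(\eta)\to\bar\bd=(ve_1,be_2,\bar P),
\]
where $s_1\ne0$, $b>0$ and $m_3v^2=k$. The derivative $\bd'(\eta)$ stays bounded.
\end{Lemma}

\begin{proof}
Equation \eqref{eq:balance} is equivalent to two equations. The first is its component orthogonal to $e_1$, divided by $m_3l_N$. The second is its scalar product with $u_N^++u_N^-$, namely
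\[
ml\langle u^+-\lambda u^-,u_N^++u_N^-\rangle-m_3\frac{l_N}{N}\,\eta\,(1+\langle u_N^+,u_N^-\rangle)=0 .
\]
Both converge in $C^1$ as functions of $(X,\eta)$.

The limit of the first is equivalent to $u_\infty^+=u_\infty^-$. Since $\Gamma$ is a transverse homoclinic orbit, this is a regular equation for the curve $X=\Gamma(s)$. On that curve the limit of the second is
\[
m\,l\,\frac{d}{ds}\,l(\Gamma(s))+2m_3l_\gamma\eta=0 .
\]
By (M2) it has a nondegenerate solution $s(\eta)$ with $s(0)=0$ and $s_1=s'(0)\neq0$. The implicit function theorem gives the claims about $X_N$.

Finally $T/N\to2l_\gamma/v$ in $C^1$, and \eqref{eq:balance} gives $D_*=-(M/m_3)N(U_b^+-U_b^-)$. The claims about $\bd$ follow from \eqref{eq:U}.
\end{proof}

\begin{Lemma}\label{lem:apart}
Parametrize the two loops at $X_N(\eta)$ by $\tau\in[0,1]$, with constant speeds. For large $N$, there are only countably many $\eta$ for which they are at the same point for some $\tau\in(0,1)$.
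\end{Lemma}

\begin{proof}
Let $Q(\eta,\tau)$ be the difference of the two positions, in a chart near a coincidence. It suffices to show that $\partial_\eta Q$ and $\partial_\tau Q$ are linearly independent there, since the coincidences are then isolated.

Suppose that this fails along a sequence $N\to\infty$. Passing to a subsequence, $\tau\to\tau_*$, and the unit velocity of the long loop converges to a velocity $w$ of $\Gamma$ or of $\gamma$. Then $\partial_\tau Q/l_N\to-w$.

The $\eta$-derivative of the long loop is a Jacobi field with bounded tangential part. By Lemma~\ref{lem:chain}, and because $u_\infty^\pm(\Gamma(s))=\Gamma'(s)$, its normal part and the derivative of that part tend to zero at both ends. By (A2) in the Appendix, the normal part tends to zero uniformly along the loop. The $\eta$-derivative of the short loop tends to $s_1J$. So linear dependence forces $J(\tau_*)$ to be a multiple of $w$.

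If $0<\tau_*<1$, then $w$ is tangent to $\gamma$, which contradicts (M3). If $\tau_*$ is $0$ or $1$, then $J(\tau_*)=\Gamma'(0)$ and $w=\pm\Gamma'(0)$. The geodesic $\Gamma$ is not closed and cannot retrace itself. So $w=\Gamma'(0)$, and the coincidence occurs within arclength $o(1)$ of an end of the long loop. But there the two points are at different distances from $X_N$, since $l_N\ne l$.
\end{proof}

We now look for a flyby that realizes these velocities. Put $K=2MN/(vb)$, and in \eqref{eq:data} take
\[
\alpha=K\kappa+ix,\qquad\beta=K\kappa-ix,
\]
with $x\in(-1,1)$ and $\ell_0$ real. We rotate the resulting flyby by $\Omega\in SO(d)$. For the unknown $y=(L_0,c,v_0,\kappa,\Omega)$ we impose
\begin{equation}\label{eq:micro}
\begin{gathered}
L^-=1,\qquad V^-=\Omega^{-1}V_*,\qquad\Omega c^-=P\,\Omega c^+,\\
\langle N\Delta V-\Omega^{-1}D_*,e_j\rangle=0\quad(2\le j\le d).
\end{gathered}
\end{equation}

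\begin{Lemma}\label{lem:gain}
For every large $N$ there are $\eta\ne0$, outside the countable set of Lemma~\ref{lem:apart}, and real $(y,x,\ell_0)$ such that:
\begin{itemize}
\item[(a)] equations \eqref{eq:micro} hold with $\bd=\bd(\eta)$, and their derivative in $y$ is invertible;
\item[(b)] $L^+=\lambda$ and $N\Delta V=\Omega^{-1}D_*$;
\item[(c)] along the solutions of \eqref{eq:micro} with $\bd$ fixed, $L^+$ has nonzero differential with respect to $(x,\ell_0)$.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $(y,\bd)$ range over a fixed small complex neighborhood of $(\bar y,\bar\bd)$, where $\bar y=(1,\bar c,v,1,I)$. By Lemma~\ref{lem:flyby}, equations \eqref{eq:micro} differ there by $O(1/N)$ from
\begin{equation}\label{eq:limit}
\begin{gathered}
L_0=1,\qquad v_0e_1=\Omega^{-1}V_*,\qquad\Omega c=P\,\Omega c,\\
\frac{vb}{v_0\kappa}=\langle\Omega^{-1}D_*,e_2\rangle,\qquad0=\langle\Omega^{-1}D_*,e_3\rangle .
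\end{gathered}
\end{equation}
For $\bd=\bar\bd$, the point $\bar y$ is a nondegenerate solution of \eqref{eq:limit}. Indeed, to first order, the second and last equations determine $v_0$ and $\Omega$, the fourth then determines $\kappa$, and the third determines $c$.

By Cauchy's estimates and the implicit function theorem, \eqref{eq:micro} has a unique solution near $\bar y$. It is nondegenerate, holomorphic in $\bd$, real for real $\bd$, and analytic in $(x,\ell_0)$. Let $G(\bd,x,\ell_0)$ be the corresponding value of $L^+$. By Lemma~\ref{lem:flyby}(i), $G-1$ is $O(N^{-2})$, and so is $\partial_\bd G$. Hence
\begin{equation}\label{eq:eta}
\eta=N\big(G(\bd(\eta),x,\ell_0)-1\big)
\end{equation}
is the fixed point equation of a contraction. It has a smooth solution $\eta(x,\ell_0)=O(1/N)$.

For this solution $L^+=\lambda$. The quantity $(mm_3/M)|V^\pm|^2-k/(L^\pm)^2$ has the same value for both signs, by conservation of energy. By \eqref{eq:balance} and the choice of $T$, the same identity holds with $V_*$, $V_*+D_*/N$, $1$ and $\lambda$ in place of $V^-$, $V^+$, $L^-$ and $L^+$. So $V^+$ and $\Omega^{-1}(V_*+D_*/N)$ have the same length. They have the same components orthogonal to $e_1$, and positive components along $e_1$, so they are equal. This proves (a) and (b).

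We claim that $\eta(x,\ell_0)$ is not constant when $N$ is large. Suppose it is. Then $\bd$ and $L^+$ are constant as well.

Modify \eqref{eq:micro} by replacing $e_2$ with $\bn$ in its last line. Regard $(\alpha,\ell_0)$ as free complex parameters, and set $\beta=2K\kappa-\alpha$. Let them range over the connected domain
\[
\alpha_0<|\alpha|<1.1\,K,\qquad|\arg\alpha|<0.1,\qquad|\operatorname{Im}\ell_0|\text{ small}.
\]
For $|\kappa-1|<0.1$ the hypotheses of Lemma~\ref{lem:flyby} hold, with $|\beta|\asymp K$. So the modified system differs by $O(N^{-1/2})$, on the whole domain, from \eqref{eq:limit} with the fourth equation replaced by
\[
\frac{ivb}{v_0\kappa}=\langle\Omega^{-1}D_*,\bn\rangle .
\]
This limit is nondegenerate at $\bar y$ for the same reason as before. Hence the modified system has a unique solution $y(\alpha,\ell_0)$ near $\bar y$. It is holomorphic, and it tends to $\bar y$ uniformly as $N\to\infty$.

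By (b), our real solutions also solve the modified system. Their parameters $(K\kappa(x,\ell_0)+ix,\ell_0)$ form a real surface in $\mathbb C^2$ whose tangent planes span $\mathbb C^2$ over $\mathbb C$. The holomorphic function $L^+$ is constant on this surface, and therefore on the whole domain.

Now take $\alpha=2\alpha_0$ and $\ell_0$ real. By Lemma~\ref{lem:flyby}(iii), $(2K)^{1/2}(L^+-1)$ tends to $F(\ell_0)$, which is not constant. For large $N$ this is a contradiction, and the claim is proved.

So the differential of $\eta(x,\ell_0)$ is nonzero on an open set, on which the values of $\eta$ fill an interval. Choose a point of this set where $\eta$ is neither zero nor in the countable set. Differentiating \eqref{eq:eta} gives (c).
\end{proof}

From now on $N$, $\eta$ and $\lambda\neq1$ are fixed, and constants may depend on them. We take $N$ so large that both loops avoid the additional bodies. Fix a line through the chosen point $(x,\ell_0)$ along which the differential in (c) is nonzero, and let $\theta$ be a coordinate on it.

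An \emph{encounter} is a point $X$ together with a solution of \eqref{eq:flat} in $T_X\M$ of total energy zero. We use the encounters obtained as follows. Take a flyby with parameters $(y,\theta)$ close to the chosen ones and with $L^-=1$, rotate it by $\Omega$, add a common velocity, and scale it by a factor close to $1$. Together with $X$, and with the energy constraint, these parameters form a manifold $\mathcal X$ of dimension $6d-2$.

The limits $U_b^\pm,U_3^\pm,L^\pm,c^\pm$ of the resulting solution are smooth functions on $\mathcal X$. Lemmas~\ref{lem:chain} and \ref{lem:gain} give a point of $\mathcal X$ for which \eqref{eq:U} holds, with $L^-=1$, $L^+=\lambda$ and $c^-=Pc^+$. Let $\bar\xi$ denote this point together with its flight time $T$. Below, $\xi$ ranges over a small neighborhood of $\bar\xi$ in $\mathcal X\times\mathbb R$.

To $\xi$, a small $h$, and a state $\mathbf w$ of the additional bodies near the chosen one, we associate an initial state of the $n$-body problem. The center of the binary is at $X$. The scaled values of $\rho,\dot\rho,R,\dot R,\dot X$ are the initial values of the encounter. The scaled energy is then $O(h^2)$. We multiply the velocity of $q_3$ by a factor $1+O(h^2)$ so that $H$ takes the prescribed value. This state depends continuously on $(\xi,\mathbf w)$.

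Let $\Phi_t$ be the geodesic flow on $T\M$.

\begin{Lemma}\label{lem:half}
The solution with this initial state exists, without collisions, for the unscaled time $hT/2$. At that time the following hold up to errors $O(h)$:
\begin{itemize}
\item the positions and scaled velocities of $X$ and $q_3$ are $\Phi_{T/2}(X,U_b^+)$ and $\Phi_{T/2}(X,U_3^+)$;
\item the scaled $L$ is $L^+$, and $c$ is the parallel transport of $c^+$ along the first of these geodesics;
\item $h^2$ times the increment of $\ell$ is $kT/(2(L^+)^3)$;
\item the state of the additional bodies is $\mathbf w$.
\end{itemize}
The same holds backward in time, with the incoming data, for a time close to $hT/(2\lambda)$.
\end{Lemma}

\begin{proof}
We use scaled time. On $0\le t\le1/h$ we compare the solution with the flat one, for which $r\asymp1+t$. Let $\Delta_1$ be the size of the difference in $(L,c,V,U_b)$, and $\Delta_2$ that in $(\ell,R)$. Both are $O(h^2)$ initially. As long as they are small, Lemma~\ref{lem:eq}(b) gives
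\[
\dot\Delta_1\lesssim(1+t)^{-3}(\Delta_1+\Delta_2)+h^3,\qquad\dot\Delta_2\lesssim\Delta_1+(1+t)^{-3}\Delta_2+h^3 .
\]
With $S(t)=\sup_{[0,t]}\Delta_1$, the second inequality gives $\Delta_2\lesssim(1+t)(S+h^2)$. The first then gives $S\lesssim h^2+\int_0^t(1+t')^{-2}S\,dt'$. By Gronwall's inequality, $\Delta_1\lesssim h^2$ and $\Delta_2\lesssim h^2(1+t)$.

At $t=1/h$, therefore, $L,c,U_b,U_3$ are within $O(h)$ of their flat limits, and $R=(V^++o(1))t$. The unscaled positions are within $O(h)$ of $X$.

For $1/h\le t\le T/(2h^2)$ we use Lemma~\ref{lem:eq}(a). As long as $r\gtrsim t$, the perturbing terms have integrals $O(h)$. So $X$ and $q_3$ stay $O(h)$-close to the stated geodesic motions, while $L$ and $c$ change by $O(h)$ in the parallel frame.

The bound $r\gtrsim t$ does persist. While $h^2t$ is below a small constant, $\dot R$ stays close to $V^+\neq0$ by Lemma~\ref{lem:eq}(b). Afterwards the two geodesic motions are a definite distance apart, by Lemma~\ref{lem:apart} and the smallness of the neighborhood of $\bar\xi$.

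Integrating $\dot\ell=k/L^3+O(r^{-3}+h^4)$ gives the increment of $\ell$. The additional bodies feel bounded forces for an unscaled time $O(h)$. The backward statement is proved in the same way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
\emph{The limit equations.} For two points $\xi,\xi'$ near $\bar\xi$, with $T$ taken from $\xi$, consider the equations
\begin{align}
&\Phi_{T/2}(X,U_i^+)=\Phi_{-T/2}(X',U_i'^-/\lambda),\qquad i=b,3,\label{eq:E1}\\
&\text{the transports of $c^+$ and $c'^-$ along the two geodesics with $i=b$ agree},\label{eq:E2}\\
&\tfrac12kT\big[(L^+)^{-3}+(\lambda L'^-)^{-3}\big]=\omega .\label{eq:E3}
\end{align}
We write \eqref{eq:E1} in fixed charts and \eqref{eq:E2} in a fixed frame near the midpoints of the loops. The constant $\omega$ is chosen so that $\xi=\xi'=\bar\xi$ is a solution. These are $6d-1$ equations $E(\xi,\xi')=0$, and $\xi$ has $6d-1$ coordinates. Let $E_1$ and $E_2$ be the two partial derivatives of $E$ at $(\bar\xi,\bar\xi)$.

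We claim that $E_1+E_2$ is invertible. Let $\delta\xi$ lie in its kernel. The endpoints of the two loops are not conjugate, so \eqref{eq:E1} with $\xi'=\xi$ is equivalent to \eqref{eq:U}, also to first order. Momentum is conserved in every encounter. Hence $\delta X$ solves the linearization of \eqref{eq:balance}, and $\delta X=0$ by Lemma~\ref{lem:chain}.

Scaling the encounter, with $T$ proportional to $L$, preserves \eqref{eq:E1} and \eqref{eq:E2}. Subtract a multiple of the generator of this scaling to make $\delta T=0$. The four velocities then have zero variation. So do $L^\pm$, because the energy is zero, and so do the scale factor and the common velocity.

What remains is a solution of the linearization of \eqref{eq:micro}, with $\bd$ fixed and $\delta L^+=0$. It vanishes by Lemma~\ref{lem:gain}(a) and (c). Thus $\delta\xi$ is a multiple of the generator of scaling. Under scaling the left side of \eqref{eq:E3} varies like $L^{-2}$, so $\delta\xi=0$. The claim is proved.

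If $n>3$, we append $\mathbf w$ to $\xi$ and the equation $\mathbf w-\mathbf w'=0$ to $E$. This multiplies $\det(E_1+zE_2)$ by a power of $1-z$. In all cases, this polynomial in $z$ is not identically zero.

\emph{The exact equations.} Assume first that $\lambda<1$. Let $h_j=h_0\lambda^j$ for $j\ge0$, with $h_0$ small. Follow the solution given by $(\xi_j,h_j)$ forward, and the solution given by $(\xi_{j+1},h_{j+1})$ backward, each for the time $h_jT_j/2$, where $T_j$ is the flight time of $\xi_j$.

We require the two final states to have the same $X,\dot X,q_3,\dot q_3,c$ and $\mathbf w$. We also require their continuously lifted phases $\ell$ to differ by $2\pi N_j$, where $N_j$ is the integer part of $\omega/(2\pi h_j^2)$. Multiply this last equation by $h_j^2$. By Lemma~\ref{lem:half}, the requirements take the form
\begin{equation}\label{eq:exact}
E(\xi_j,\xi_{j+1})+g_j(\xi_j,\xi_{j+1})=0,\qquad|g_j|\le Ch_j ,
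\end{equation}
where each $g_j$ is continuous on a neighborhood of $(\bar\xi,\bar\xi)$ that does not depend on $j$ or $h_0$.

If \eqref{eq:exact} holds, the two states agree in all variables except possibly $L$. They have the same energy, and the scaled energy has derivative $k/L^3+o(1)>0$ with respect to $L$. So they coincide.

\emph{Solving the exact equations.} We use the Lyapunov--Perron method. Take coordinates with $\bar\xi=0$. Choose $\varrho\in(\lambda,1)$ such that $E_1+zE_2$ is invertible on the circle $|z|=\varrho$. Near this circle
\[
(E_1+zE_2)^{-1}=\sum_{p\in\mathbb Z}B_pz^p,\qquad\sum_p\|B_p\|\varrho^p<\infty,
\]
with real matrices $B_p$. For a sequence $f=(f_j)_{j\ge0}$, extended by zero to $j<0$, put $(Bf)_j=\sum_pB_pf_{j+p}$. Then
\[
E_1(Bf)_j+E_2(Bf)_{j+1}=f_j .
\]
The operator $B$ is bounded for the norm $\sup_j\varrho^{-j}|f_j|$. On bounded sets it is continuous for the product topology.

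Let $\mathcal K$ be the set of sequences with $|\xi_j|\le h_0^{2/3}\varrho^j$. It is convex, and compact in the product topology. To $\xi\in\mathcal K$ associate $Bf$, where
\[
f_j=E_1\xi_j+E_2\xi_{j+1}-E(\xi_j,\xi_{j+1})-g_j(\xi_j,\xi_{j+1}).
\]
We have $|f_j|\lesssim h_0^{4/3}\varrho^{2j}+h_j\lesssim h_0\varrho^j$. So for small $h_0$ this is a continuous map of $\mathcal K$ into itself. By the Schauder--Tychonoff theorem it has a fixed point, which solves \eqref{eq:exact} for every $j$.

\emph{The singular solution.} The pieces join into one solution without collisions, defined up to the time
\[
t^*=\sum_jh_jT_j<\infty .
\]
During the $j$-th flight we have $t^*-t\asymp h_j$, $\dist(q_1,q_2)\asymp h_j^2$ and $|\dot q_3|\asymp1/h_j$. So the solution cannot be continued. Each of $q_1,q_2,q_3$ goes around its loop infinitely many times, and has no limit. The other bodies have bounded velocities, so they converge.

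In the middle of the $j$-th flight, $L=h_0\lambda^{j+1}(1+o(1))$. Hence values of $h_0$ that differ modulo powers of $\lambda$ give different orbits.

If $\lambda>1$, we argue in the same way with indices $j\le0$ and $\varrho\in(1,\lambda)$. This gives a solution that is singular in the past, and we reverse time.
\end{proof}

\section{Non-collision singularities on closed manifolds}\label{sec:closed}

In both cases below, $\sigma$ will be close to an orientation preserving closed geodesic $\sigma_0$, and $\gamma$ will be a closed geodesic with a different image. Any closed geodesic becomes orientation preserving when traversed twice.

The geodesics $\gamma$ and $\sigma_0$ are nowhere tangent. So (M3) holds as soon as $\sigma$ is close enough to $\sigma_0$ and $J$ is close enough to the unit tangent of $\sigma_0$. This is the case when $\Gamma'(0)$ is close to a unit tangent of $\sigma_0$ at which the endpoints of $\sigma_0$ are not conjugate.

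\subsection{Manifolds of negative curvature}

\begin{Proposition}\label{prop:neg}
Every closed manifold of negative sectional curvature contains a mirror configuration.
\end{Proposition}

\begin{proof}
Choose $\sigma_0$ and $\gamma$ as above. There are no conjugate points, so every $X$ near $\sigma_0(0)$ carries a nearby loop, of length $l(X)$. A free homotopy class contains only one closed geodesic. Hence $u^+(X)\ne u^-(X)$ when $X$ is not on $\sigma_0$.

Fix such an $X$, very close to $\sigma_0(0)$. Let $\Gamma_0$ be the geodesic through $X$ in the direction $u^++u^-$. Since $\nabla l=u^--u^+$, the function $l(\Gamma_0(s))$ has a critical point at $s=0$.

Its second derivative there is the index form of the normal part of $J$. This normal part is not zero, because $\Gamma_0'(0)$ is not parallel to $u^+$. The index form is positive definite in negative curvature, so the critical point is nondegenerate.

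By (A3), we can approximate $\Gamma_0'(0)$ by a velocity of a geodesic $\Gamma$ homoclinic to $\gamma$, and (M1) is automatic. The nondegenerate critical point persists on $\Gamma$, and we take it as $X_0$. Then (M2) holds. So does (M3), since $\Gamma'(0)$ is close to the unit tangent of $\sigma_0$.
\end{proof}

\subsection{Surfaces with positive entropy}

\begin{Proposition}\label{prop:surf}
A closed surface whose geodesic flow has positive topological entropy contains a mirror configuration.
\end{Proposition}

\begin{proof}
By (A4) the flow has a horseshoe. In it we choose closed geodesics $\sigma_0$ and $\gamma$ with different images, such that both branches of $W^u(\sigma_0)$ meet $W^s(\gamma)$ transversally, and both branches of $W^s(\sigma_0)$ meet $W^u(\gamma)$ transversally. Traversing $\sigma_0$ twice if necessary, we may assume that it preserves orientation and has multipliers $\Lambda^{\pm1}$ with $\Lambda>1$. Let $l_0$ be its length.

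Use Fermi coordinates $(x,y)$ along $\sigma_0$. Let $j_u,j_s$ be the normal Jacobi fields with
\[
j_u(x+l_0)=\Lambda j_u(x),\qquad j_s(x+l_0)=\Lambda^{-1}j_s(x).
\]
Their Wronskian $\mathcal W=j_u'j_s-j_uj_s'$ is a nonzero constant. The ratio $\chi=j_u/j_s$ satisfies $\chi'=\mathcal W/j_s^2\neq0$ and $\chi(x+l_0)=\Lambda^2\chi(x)$. Hence $\chi$ takes all positive values or all negative values.

Apply the $p$-th power of the Poincar\'e map of $\sigma_0$ to an arc of $W^u(\gamma)$ that crosses $W^s(\sigma_0)$. Apply its $(-p)$-th power to an arc of $W^s(\gamma)$ that crosses $W^u(\sigma_0)$. By the inclination lemma, the two images become $C^1$-close to the local unstable and stable manifolds of $\sigma_0$. So for large $p$ they intersect transversally.

This gives geodesics $\Gamma_p$, transversally homoclinic to $\gamma$, of the form
\[
y=\Lambda^{-p}\big(Aj_u(x)+Bj_s(x)+o(1)\big)
\]
in $C^2$ on compact intervals of $x$. Here $A,B\neq0$, and their signs depend on the branches used. We choose the branches so that $\chi(x_0)=B/A$ for some $x_0$.

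Near $x_0$ we have $j_uj_s\ne0$. Therefore the stable and unstable manifolds of $\sigma_0$ are transverse to the fibers there. By $C^1$-closeness, so are those of $\gamma$ along $\Gamma_p$, which gives (M1).

For $x$ near $x_0$, the Jacobi field $j_s(x)j_u-j_u(x)j_s$ vanishes at $x$ but not at $x+l_0$. So the endpoints of $\sigma_0$, based at $x$, are not conjugate. The normal Jacobi field with value $1$ at both $x$ and $x+l_0$ is
\[
\frac1{1+\Lambda}\,\frac{j_u}{j_u(x)}+\frac\Lambda{1+\Lambda}\,\frac{j_s}{j_s(x)} .
\]
The difference of its derivatives at the two ends is $\partial_y^2l(x,0)$. Hence the length of the loop at $(x,y)$ is
\[
l(x,y)=l_0+\frac{C\,y^2}{j_u(x)j_s(x)}+O(y^3),\qquad C=\frac{\Lambda-1}{2(\Lambda+1)}\,\mathcal W\neq0 .
\]
Along $\Gamma_p$, the function $\Lambda^{2p}(l-l_0)$ therefore converges in $C^2$ to
\[
C\big(A^2\chi+2AB+B^2/\chi\big).
\]
This limit has a nondegenerate critical point at $x_0$. So for large $p$ the restriction of $l$ to $\Gamma_p$ has a nondegenerate critical point $X_0$ close to $(x_0,0)$.

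At this point $\Lambda^py\to2Aj_u(x_0)\ne0$. Thus $\partial_yl\ne0$, that is, $u^+\ne u^-$. This proves (M2). Finally, the velocity of $\Gamma_p$ at $X_0$ tends to the unit tangent of $\sigma_0$, which gives (M3).
\end{proof}

\subsection{The main theorem}

\begin{Theorem}\label{thm:main}
Let $\M$ be a closed manifold with a smooth metric, and assume one of the following:
\begin{enumerate}
\item $\M$ is a surface of negative Euler characteristic;
\item $\M$ is a surface whose geodesic flow has positive topological entropy;
\item $\M$ has dimension three and negative sectional curvature.
\end{enumerate}
Then, for every Newtonian potential, every $n\ge3$ and all positive masses, every energy level of the $n$-body problem contains a continuum of solutions with a non-collision singularity. For $n=2$ there are none.

On every closed surface, condition \textup{(2)} holds for a $C^2$-open and dense set of metrics. Among the positively curved metrics on the sphere, it holds for a $C^\infty$-open and dense set.
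\end{Theorem}

\begin{proof}
By (A5), condition (1) implies (2), and (2) holds for the stated sets of metrics. Propositions~\ref{prop:neg} and \ref{prop:surf} provide a mirror configuration, so Theorem~\ref{thm:general} applies. The case $n=2$ is Proposition~\ref{prop:two}.
\end{proof}

\appendix

\section{Facts from hyperbolic dynamics}
We state here the results used above. Textbook accounts of (A1)--(A3) can be found in \cite{KH}.

\begin{itemize}
\item[(A1)] \emph{Inclination lemma.} Suppose that a disc meets the stable manifold of a hyperbolic fixed point transversally, and has the dimension of the unstable manifold. Then its forward iterates contain discs that converge in $C^1$ to the local unstable manifold.

\item[(A2)] A hyperbolic periodic orbit and a transverse homoclinic orbit together form a compact hyperbolic set. Consider an orbit segment that stays close to such a set, and a solution of the variational equation along it, modulo the flow direction. Its norm is at most a fixed constant times the sum of its norms at the two ends.

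\item[(A3)] The geodesic flow of a closed manifold of negative curvature is a transitive Anosov flow with infinitely many closed orbits. Its stable and unstable manifolds are transverse to the fibers. The orbits homoclinic to any given closed orbit are transverse and dense.

\item[(A4)] A smooth flow without fixed points on a closed three-dimensional manifold, with positive topological entropy, has a hyperbolic set that is the suspension of a horseshoe \cite{Ka,LS}. For all but finitely many periodic orbits of a horseshoe, both stable and both unstable branches contain other points of the horseshoe \cite{NP}. Each such branch meets transversally the opposite invariant manifold of every periodic orbit of the horseshoe.

\item[(A5)] The geodesic flow has positive topological entropy for every metric on a closed surface of negative Euler characteristic \cite{Din}. The same is true for a $C^2$-open and dense set of smooth metrics on any closed manifold of dimension at least two \cite{Co}, and for a $C^\infty$-open and dense set of positively curved metrics on the two-sphere \cite{KW}.
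\end{itemize}

\end{document}
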